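\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{examples}[subsection]{Examples}
\newtheorem{remark}[subsection]{Remark}
\newenvironment{demo}[1]{\par\smallskip\noindent{\bf #1.}}{\par\smallskip}
\numberwithin{equation}{subsection}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}\def\ep{\epsilon}
\def\la{\lambda}\def\si{\sigma}\def\La{\Lambda}\def\Ga{\Gamma}\def\p{\partial}
\def\R{\mathbb R}\def\C{\mathbb C}\def\N{\mathbb N}
\def\cG{\mathcal G}\def\cE{\mathcal E}\def\cH{\mathcal H}
\def\<{\langle}\def\>{\rangle}
\let\on=\operatorname
\renewcommand{\Re}{\on{Re}}\renewcommand{\Im}{\on{Im}}

\title[Symmetric representations of hyperbolic polynomials]
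{Smooth hyperbolic polynomials are characteristic polynomials of smooth symmetric matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{hyperbolic polynomials, smooth roots, determinantal representations, o-minimality}
\subjclass[2020]{26C10, 15A54, 47A55, 03C64}

\begin{document}

\begin{abstract}
We prove that every $C^\infty$ curve of monic hyperbolic polynomials of degree $n$ is the characteristic polynomial of a $C^\infty$ curve of real symmetric $n\times n$ matrices. No definability or non-flatness is assumed. If the coefficients are $C^{np}$, the matrix can be chosen $C^p$, and likewise in H\"older classes, with uniform bounds. These exponents are sharp. As consequences we obtain a necessary and sufficient condition for the existence of $C^p$ roots, $C^p$ roots for all definable $C^{np}$ curves, and $W^{2,1}$ roots for all $C^{2n-1,1}$ curves.
\end{abstract}

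\maketitle

\section{Introduction}

Let $P(t)$ be a curve of monic polynomials of degree $n$ which are hyperbolic, that is, have no non-real roots. Real analytic coefficients give real analytic roots \cite{Rellich}. For $C^\infty$ coefficients the roots can be chosen $C^1$ and twice differentiable (see \cite{Bronshtein}, \cite{COP}, \cite{PR15}), but in general not $C^{1,\theta}$ for any $\theta>0$ \cite{BBCP}. Higher regularity is known under restrictions on the way the roots meet. They can be chosen $C^\infty$ if no two of them have infinite order of contact \cite{AKLM}, or, by the main theorem of Rainer's paper \cite{R11}, if the coefficients are definable in an o-minimal structure. Sufficient conditions for $C^p$ roots in terms of the orders of contact are found in \cite{R11} and \cite{R14}, and for $n=2$ in terms of local minima in \cite{BCP}. See \cite{PRsurvey} for a survey.

To parameterize the roots is to write $P$ as the characteristic polynomial of a diagonal matrix. We show that, with \emph{symmetric} in place of \emph{diagonal}, Rainer's theorem holds without the definability hypothesis. Suppose that no root has multiplicity greater than $m$ (for instance, $m=n$). Then $P(t)(x)=\det(x-A(t))$ for a curve $A$ of real symmetric $n\times n$ matrices, where
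\begin{itemize}
\item $A$ is $C^\infty$ if $P$ is $C^\infty$ (theorem \ref{smooth});
\item $A$ is $C^p$ if $P$ is $C^{mp}$ (theorem \ref{finite});
\item $A$ is H\"older of order $\al\ge1$ if $P$ is H\"older of order $m\al$ (theorems \ref{uniform} and \ref{finite}).
\end{itemize}
The factor $m$ cannot be lowered (examples \ref{sharp}). Thus the perturbation theory of hyperbolic polynomials in one parameter reduces to that of symmetric matrices.

The theorem of \cite{R11} follows, in the stronger form that definable $C^{mp}$ coefficients give definable $C^p$ roots, whatever the orders of contact. For arbitrary $C^{mp}$ curves, $p\le\infty$, we characterize the existence of $C^p$ roots (theorem \ref{roots}). We also obtain a second order version of Bronshtein's theorem: $C^{2m-1,1}$ curves have roots in $W^{2,1}_{\rm loc}$ (corollary \ref{second}). This regularity was known for eigenvalues of Hermitian matrices \cite{R22}.

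Two cases of the representation theorem were known. For polynomial coefficients it is a theorem of Hanselka \cite{Hanselka}, which implies the theorem of Helton and Vinnikov \cite{HV}. For $n=2$ and finite $p$ it is Bony's theorem \cite{Bony} that a non-negative $C^{2p}$ function on an interval is a sum of two squares of $C^p$ functions. The $C^\infty$ statement appears to be new even for $n=2$; see remark \ref{squares}. It does not extend to arbitrarily many parameters: $x^2-(t_1^2+t_2^2+t_3^2)$ has no representation that is differentiable at $0$, since the quadratic form has rank $3$.

The proof first produces a matrix with approximately the right spectrum, by spectral factorization, and then corrects it by induction on the degree. Spectral factorization was used in \cite{GKVW} to obtain Hermitian representations of polynomials. We apply it to a quasi-symmetrizer, in the spirit of \cite{DS}, which is compatible with Euler's bilinear form (cf.\ \cite{Hanselka}), and we read off the regularity from a pseudoanalytic extension \cite{Dynkin}. The treatment of flat points by Whitney intervals follows \cite{FP} and \cite{Bony}.

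\section{H\"older norms and gluing}

\subsection{Notation}\label{not}
Throughout, $I$ is an open and $J$ a compact interval, and $cJ$ is the concentric interval of length $c|J|$. We consider curves of hyperbolic polynomials
\[
P(t)(x)=x^n+\sum_{j=1}^n(-1)^ja_j(t)x^{n-j}
\]
with ordered roots $\la_1\le\dots\le\la_n$, and we put $\si:=\la_n-\la_1$. A \emph{representation} of $P$ is a curve $A$ of real symmetric matrices with characteristic polynomial $P$. Matrices carry the operator norm; their real and imaginary parts are taken entrywise. We write $\lesssim$ and $\asymp$ for inequalities up to constants. Subtracting $a_1/n$ from the roots and from $A$, we may always reduce to $a_1=0$. Then $-2a_2=\sum\la_j^2$, so that
\begin{equation}\label{dom}
|a_j|^{1/j}\lesssim|a_2|^{1/2}\asymp\si\asymp|A|.
\end{equation}

We use three standard facts. Near a product of coprime monic polynomials, the factors depend analytically on the product (the splitting lemma, \cite[3.4]{AKLM}). The ordered roots are locally $1/n$-H\"older functions of the coefficients. If $B$ is real symmetric and $M$ is any matrix with real spectrum, their ordered eigenvalues differ by at most $2n|M-B|$ (by the Bauer--Fike theorem and continuity).

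\subsection{Norms}\label{norms}
For $\ga=k+\theta\ge1$, with $k\in\N$ and $0<\theta\le1$, let $\La^\ga:=C^{k,\theta}$. In particular $\La^p=C^{p-1,1}$. Let $[f]_{\ga,J}$ be the $\theta$-H\"older seminorm of $f^{(k)}$ on $J$, and set
\[
\|f\|_{\ga,J}:=\sup_J|f|+|J|^\ga[f]_{\ga,J},\qquad \<P\>_{\ga,J}:=\max_j\|a_j\|_{\ga,J}^{1/j}.
\]
These quantities are invariant under affine changes of $t$. By the interpolation inequalities, $\|f\|_{\ga,J}$ dominates, up to constants, $|J|^i\sup_J|f^{(i)}|$ for $i\le\ga$ and $\|f\|_{\ga',J}$ for $\ga'\le\ga$. Hence products and compositions with smooth maps obey the usual bounds. For example, $\|f\|_{\ga,J}\lesssim\inf_J|f|$ implies $\|1/f\|_{\ga,J}\lesssim1/\inf_J|f|$. On polynomials of bounded degree, $\|f\|_{\ga,J}\asymp\sup_J|f|$.

\subsection{Frames}\label{frames}
If $\Pi=(\Pi_\nu)$ and $\Pi'=(\Pi'_\nu)$ are nearby systems of complementary orthogonal projections of $\R^n$, let $W(\Pi,\Pi')$ be the orthogonal polar factor of $\sum\Pi_\nu\Pi'_\nu$. It depends smoothly on $(\Pi,\Pi')$ and conjugates each $\Pi'_\nu$ into $\Pi_\nu$.

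Suppose that $\|\Pi\|_{\ga,J}\lesssim1$. Fix $t_0\in J$ and put $t_i=t_0+i(t-t_0)/l$, with $l$ large but bounded. Multiplying the matrices $W(\Pi(t_i),\Pi(t_{i-1}))$, $1\le i\le l$, and a constant matrix, we get $U:J\to\on{SO}(n)$ such that the $U^T\Pi_\nu U$ are constant coordinate projections. It is as regular as $\Pi$, and $\|U\|_{\ga,J}\lesssim1$.

\subsection{Chains}\label{chains}
Let $\rho\ge0$ be bounded, continuous and \emph{slowly varying}: for some $c>0$ we have $\rho(t)/2\le\rho(t')\le2\rho(t)$ if $|t'-t|\le c\rho(t)$. Lipschitz functions are examples. Walk through each component of $\{\rho>0\}$ in steps of length $c'\rho$, with $c'$ a small constant, and enlarge the steps slightly. This gives a \emph{chain} for $\rho$: a cover of $\{\rho>0\}$ by intervals $J_i$ such that $\rho\asymp|J_i|$ on $4J_i$, only consecutive intervals meet, and their overlap has comparable length.

If $E=0$ on $\{\rho=0\}$ and $\|E\|_{\ga,J_i}\lesssim|J_i|^\ga$ for all $i$, then $E\in\La^\ga$ and $[E]_\ga\lesssim1$. Indeed, $|E^{(i)}|\lesssim\rho^{\ga-i}\lesssim\on{dist}(\cdot,\{\rho=0\})^{\ga-i}$ for $i\le k$, and two points $t,t'$ either lie in a common $J_i$ or satisfy $\rho(t)+\rho(t')\lesssim|t-t'|$. Similarly, $E$ is $C^p$ if it is $C^p$ on each $J_i$ and $\|E\|_{p,J_i}=o(|J_i|^p)$ as $|J_i|\to0$.

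\begin{lemma}[Gluing lemma]\label{glue}
Let $A,B\in\La^\ga(J)$ be representations of the same curve $P$. There is a representation $D$ of $P$ which equals $A$ on the left quarter of $J$, equals $B$ on the right quarter, and satisfies
\[
\|D\|_{\ga,J}\le C(n,\ga)\,(\|A\|_{\ga,J}+\|B\|_{\ga,J}).
\]
If $A$ and $B$ both belong to $C^p$, to $C^\infty$ or to some $\La^{\ga'}$, then so does $D$.
\end{lemma}

\begin{demo}{Proof}
We use induction on $n$; for $n=1$ we have $A=B$. Assume that $a_1=0$, $J=[-1,1]$, and that both norms are at most $1$. Let $\ep=|A(t_0)|$ be the maximum of $|A|=|B|$ on $\frac12J$. If $\ep=0$, we pass from $A$ to $B$ at $0$.

Otherwise, choose $J_1\subseteq\frac12J$ of length $c\ep^{1/\ga}$ with $t_0\in J_1$. Then $\|A\|_{\ga,J_1}+\|B\|_{\ga,J_1}\lesssim\ep$. Since $A(t_0)$ has trace $0$, its spectrum has a gap of length at least $\ep/n$. For a small constant $c$, the middle half of this gap contains no root of $P(t)$, $t\in J_1$. By \ref{frames},
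\[
A=U(A_1\oplus A_2)U^T,\qquad B=V(B_1\oplus B_2)V^T\quad\text{on }J_1,
\]
where $U,V$ take values in $\on{SO}(n)$ and have norms $\lesssim1$, and $A_i,B_i$ have the same characteristic polynomial and norms $\lesssim\ep$. Glue $A_i$ and $B_i$ to $D_i$ by induction.

There is $W:J_1\to\on{SO}(n)$ of norm $\lesssim1$ which equals $U$ on the left quarter and $V$ on the right quarter of $J_1$: reparameterize $U$ and $V$ so that they become constant towards the middle, and join the two constants along a geodesic. Put $D=W(D_1\oplus D_2)W^T$ on $J_1$, and continue it by $A$ to the left and by $B$ to the right. Then $[D]_{\ga,J_1}\lesssim\ep|J_1|^{-\ga}\lesssim1$. No step loses regularity.
\qed\end{demo}

In particular, the existence of a representation in any of these classes is a local question.

\section{Tame intervals}

\subsection{}\label{set}
Fix $n\ge2$ and $\al\ge1$, and put $N:=n\al$. In this section and the next, $P$ is defined on $[-4,4]$ and satisfies
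\begin{equation}\label{nondeg}
a_1=0,\qquad\<P\>_{N,[-4,4]}\le K_0,\qquad|a_2^{(k)}|\ge1/K_0\ \text{ on }[-4,4]
\end{equation}
for some integer $0\le k<2\al$. Constants depend only on $n$, $\al$ and $K_0$. Let $2\be$ be the largest integer less than $2\al$. Since $\be<\al$, we can fix $0<\eta<1/4$ such that $\al+2\eta\notin\N$ and
\begin{equation}\label{eta}
(n-1)(\al+3\eta)+\be\le(1-2\eta)N.
\end{equation}
Put $q:=\al+\eta$ and $q':=\al+2\eta$, and fix an integer $L\ge(\al+3\eta)/\eta$.

An interval in $[-4,4]$ of radius $r\le1$ is called \emph{tame} if on this interval:
\begin{enumerate}
\item[(T1)] Each $\la_j$ is within $r^q$ of a real polynomial of degree at most $L$.
\item[(T2)] The maximum of each $|\la_i-\la_j|+r^q$ is at most twice its minimum.
\item[(T3)] $\si\ge r^\be$.
\end{enumerate}
Let $\cG_r$ be the set of $t$ such that $[t-r',t+r']$ is tame for all $0<r'\le r$.

\begin{lemma}\label{good}
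For all $J\subseteq[-4,4]$ and $r>0$ we have $|J\setminus\cG_r|\lesssim r^\eta(|J|+r^{1-2\eta})$.
\end{lemma}

\begin{demo}{Proof}
We may assume that $r$ is small. It suffices to find a set $X_r$ whose intersection with any $J$ obeys this bound, such that $[t-r',t+r']$ is tame for $t\in[-4,4]\setminus X_r$ and $r/2\le r'\le r$. The lemma then follows by summing over $r,r/2,r/4,\dots$.

Put $R=r^{1-2\eta}$, $R_1=r^{1-\eta}$ and $\de=r^{q'}$. Divide $[-4,4]$ into pieces of length between $R$ and $2R$. For each piece, let $T(z)$ arise from $P$ by replacing the coefficients with their Taylor polynomials of degree $<N$ at the center. Let $Z\subseteq\C$ be the finite set where $T(z)$ has fewer distinct roots than it has generically. It lies in the zero set of a subdiscriminant of $T$ which is not identically zero (see \cite[4.1]{R11}), so its cardinality is bounded.

Let $X_r$ consist of the points of each piece within $R_1$ of the corresponding set $Z$, and of all points within $r$ of $\{\pm4\}\cup\{\si<r^\be\}$. By \eqref{dom} and \eqref{nondeg}, the set $\{\si<r^\be\}$ is empty if $k=0$. Otherwise it is covered by boundedly many intervals of length $\lesssim r^{2\be/k}\le r$. Hence $|X_r\cap J|\lesssim R_1(|J|/R+1)$, as required.

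Let $t\notin X_r$, and let $t'$ be real with $|t'-t|\le r$. Property (T3) is clear. On the disc $|z-t|<R_1$ the roots of $T(z)$ are holomorphic functions $\zeta_1,\dots,\zeta_n$. They are bounded, and any two are either identical or nowhere equal. If $x\in\C$ has distance at least $\de/2n$ from the roots of $P(t')$, then
\[
|P(t')(x)|\gtrsim\de^{n-1}\si(t')\ge\de^{n-1}r^\be.
\]
The coefficients of $P(t')-T(t')$ are $O(R^N)$, and $R^N\le r^\eta\de^{n-1}r^\be$ by \eqref{eta}. By Rouch\'e's theorem, the $\zeta_j(t')$ can be matched with the roots of $P(t')$ with errors at most $\de$.

Suppose that $d=\zeta_i-\zeta_j$ is not identically zero. Then $\log(C/|d|)$ is a positive harmonic function on the disc. Harnack's gradient estimate gives, for $|z-t|\le R_1/2$,
\[
|d'|\le4R_1^{-1}|d|\log(C/|d|)\lesssim R_1^{-1}\log(1/r)\,(|d|+\de).
\]
Since $r/R_1=r^\eta$, Gronwall's inequality yields
\begin{equation}\label{const}
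|d(t')-d(t)|\le\tfrac1{10}(|d(t)|+\de).
\end{equation}
Number the $\zeta_j$ so that their real parts increase at $t$. Since $|\Im\zeta_j(t)|\le\de$, \eqref{const} shows that $\Re(\zeta_j-\zeta_i)(t')\ge-\de$ for $i<j$. It follows that $|\la_j(t')-\Re\zeta_j(t')|\le2\de$. As $\de=r^\eta r^q$, this and \eqref{const} give (T2). Finally, the Taylor polynomial of $\zeta_j$ of degree $L$ at $t$ approximates $\zeta_j(t')$ up to $C(r/R_1)^{L+1}\le\de$. This gives (T1).
\qed\end{demo}

For $z=t+i\tau$ in the upper half plane $\C_+$, let $\omega_z$ be the Poisson measure on $\R$.

\begin{lemma}\label{rho}
There is a $1$-Lipschitz function $\rho:\R\to[0,1/4]$ such that:
\begin{enumerate}
\item[(1)] If $\rho(t)>0$, then $[t-\rho(t),t+\rho(t)]$ lies in a tame interval of radius $2\rho(t)$. In particular, $\si\ge\rho^\be$.
\item[(2)] $\displaystyle\int_{-3}^3\log\frac1\rho\,d\omega_z\le\frac1{1-2\eta}\log\frac1\tau+C$ \ for $0<\tau\le1$.
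\end{enumerate}
\end{lemma}

\begin{demo}{Proof}
Let $\rho(t)$ be the supremum of $0$ and of the numbers $\min(t-e,e'-t)$, taken over all $e<e'$ with $e,e'\in\cG_{2(e'-e)}$. If $\rho(t)>0$, choose a pair for which this minimum exceeds $\rho(t)/2$. Then $e'-e>\rho(t)$. So one of $e,e'$ is a point of $\cG_{2\rho(t)}$ within $\rho(t)$ of $t$, which proves (1).

If $\rho(t)<r$, one of the intervals $[t-2r,t-r]$ and $[t+r,t+2r]$ misses $\cG_{8r}$. For $J\subseteq[-3,3]$ and $r\le1/2$, Fubini's theorem and lemma \ref{good} therefore give
\[
|J\cap\{\rho<r\}|\le\frac1r\int_J\big|[t-2r,t+2r]\setminus\cG_{8r}\big|\,dt\lesssim r^\eta(|J|+r^{1-2\eta}).
\]
The measure $\omega_z$ is dominated by a constant times an average of normalized Lebesgue measures on intervals of length at least $\tau$. Thus $\omega_z([-3,3]\cap\{\rho<r\})\lesssim r^\eta$ for $r\le\tau^{1/(1-2\eta)}$. For larger $r$ we use the bound $1$. Integration against $dr/r$ over $(0,1)$ gives (2).
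\qed\end{demo}

\section{Approximate representations}

Let $P_a$ be the monic polynomial with coefficients $a=(a_1,\dots,a_n)$, and let $\on O(n,\C)=\{g:g^Tg=1\}$.

\begin{lemma}\label{quasi}
There is a polynomial map $\Ga$ from $\C^n$ to the complex symmetric $n\times n$ matrices such that $\Ga(a)$ has characteristic polynomial $P_a$ and the following holds. If $P_a$ is hyperbolic, $|a|\lesssim1$ and $0<s\le1$, there is $g\in\on O(n,\C)$ with
\[
|\Im(g\Ga(a)g^{-1})|\lesssim s,\qquad|g|^2\lesssim s^{2-n}(s+\si)^{-1},
\]
and $g^*g$ depends continuously on $(a,s)$.
\end{lemma}

\begin{demo}{Proof}
Identify $V=\C[x]/(P_a)$ with the polynomials of degree $<n$. Let $\ell(f)$ be the coefficient of $x^{n-1}$, and let $X$ be multiplication by $x$. It is symmetric for the bilinear form $S(f,h)=\ell(fh\bmod P_a)$. In the monomial basis, $S$ has the matrix $S_0(1+Y)$, where $S_0$ has ones on the antidiagonal and zeros elsewhere, $Y$ is strictly triangular and polynomial in $a$, and $S_0Y$ is symmetric. The finite binomial series $(1+Y)^{-1/2}$ transforms $S$ into $S_0$. After a further constant change of basis we have an $S$-orthonormal basis $e_1,\dots,e_n$ which depends polynomially on $a$. Let $\Ga(a)$ be the matrix of $X$ in this basis.

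Give $V$ the Hermitian norm
\[
\|f\|^2=\int_\R|\phi(\xi)|^2\,d\xi,\qquad\phi(\xi)=\frac{f(\xi+is)}{P_a(\xi+is)}.
\]
Since $Xf=xf-\ell(f)P_a$, the function belonging to $Xf$ is $(\xi+is)\phi-\ell(f)$. The poles of $\phi$ lie in the lower half plane, so $\int_{-R}^R\phi\to-i\pi\ell(f)$ as $R\to\infty$. Hence
\[
\Im\<Xf,f\>=s\|f\|^2-\pi|\ell(f)|^2.
\]
The trace of $X$ is real, so $\pi\|\ell\|^2=ns$ and $\|X-X^*\|\le2ns$. Separating the factors of $P_a$ which belong to the root nearest to $\xi$ and to the root farthest from $\xi$, we find
\[
|P_a(\xi+is)|\gtrsim s^{n-2}(s+\si)\min_j|\xi+is-\la_j|.
\]
Consequently
\begin{equation}\label{oneell}
\|1\|\,\|\ell\|\lesssim s^{2-n}(s+\si)^{-1}.
\end{equation}

By Takagi's factorization, $S$ is diagonal with positive entries in some orthonormal basis of $V$. After rescaling, this basis is $S$-orthonormal and orthogonal for $\|\cdot\|$. In other words, the Gram matrix of $\|\cdot\|$ in the basis $(e_k)$ is $H=g^*\on{diag}(h_k)g$, with $g\in\on O(n,\C)$ and $h_k>0$. The matrix $G=g^*g$ is the unique positive solution of $G\overline HG=H$, so it is continuous in $(a,s)$.

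In the new basis, $X$ has the symmetric matrix $M=g\Ga(a)g^{-1}$. In the normalized new basis, $X-X^*$ has the entries $(h_k/h_l)^{1/2}M_{kl}-(h_l/h_k)^{1/2}\overline{M_{kl}}$. Taking imaginary parts, we get $|\Im M_{kl}|\le ns$. Since $\on{tr}M^2$ is bounded, it follows that $|M|\lesssim1$.

Let $v$ be the vector of new coordinates of $1\in V$. Then $\|1\|^2=\sum h_k|v_k|^2$. Since $\ell=S(\cdot,1)$, we have $\|\ell\|^2=\sum h_k^{-1}|v_k|^2$. So $|v|^2\le\|1\|\,\|\ell\|$. The columns of $g$ are the vectors $e_k(M)v$. Thus $|g|\lesssim|v|$, and \eqref{oneell} completes the proof.
\qed\end{demo}

\begin{lemma}\label{outer}
Let $g:\R\to\on O(n,\C)$ be such that $g^*g$ is measurable and bounded. There is a bounded holomorphic $Q:\C_+\to\on O(n,\C)$ whose boundary values are almost everywhere of the form $u(t)g(t)$, with $u(t)$ real orthogonal. It satisfies $\log|Q(z)|\le\int\log|g|\,d\omega_z$.
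\end{lemma}

\begin{demo}{Proof}
By the theorem of Wiener and Masani \cite{WM}, a measurable positive matrix function which is bounded together with its inverse equals $Q^*Q$ almost everywhere, where $Q$ and $Q^{-1}$ are bounded and holomorphic in $\C_+$. Apply this to $g^*g$. Then $u=Qg^{-1}$ is unitary, and $QQ^T=uu^T$ on $\R$.

So $QQ^T$ and its inverse are bounded holomorphic functions with unitary boundary values. Both have norm at most $1$ in $\C_+$. Thus $QQ^T$ is unitary there, and hence constant. A symmetric unitary matrix equals $ww^T$ for a unitary $w$. Replacing $Q$ by $w^{-1}Q$, we achieve $QQ^T=1$. Now $u$ is unitary and orthogonal, hence real. The inequality holds because $\log|Q|$ is bounded and subharmonic.
\qed\end{demo}

\begin{proposition}\label{approx}
In the setting of \ref{set}, there is a curve $A_0$ of real symmetric matrices with $\|A_0\|_{q,[-2,2]}\lesssim1$ whose ordered eigenvalues differ from the $\la_j$ by at most $C\rho^q$ on $[-2,2]$.
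\end{proposition}

\begin{demo}{Proof}
Let $\rho_\de=\max(\rho,\de)$, where $0<\de<1/4$. By the Arzel\`a--Ascoli theorem, it is enough to prove the assertion with $\rho_\de$ in place of $\rho$ and with constants independent of $\de$.

(I) \emph{A complex symmetric matrix.} For $|t|\le3$, let $g(t)$ be given by lemma \ref{quasi} for $a(t)$ and $s=\rho_\de(t)^{q'}$. Put $g=1$ elsewhere. By \ref{rho}(1), $|g|^2\lesssim\rho^{-(n-2)q'-\be}$ on $[-3,3]$. Let $Q$ be given by lemma \ref{outer}. By \ref{rho}(2) and \eqref{eta},
\[
|Q(t+i\tau)|^2\lesssim\tau^{-((n-2)q'+\be)/(1-2\eta)}\le\tau^{q'-N}\qquad(0<\tau\le1).
\]

Let $\chi$ be a cutoff function supported in $[-3,3]$ and equal to $1$ on $[-5/2,5/2]$. Apply Whitney's extension theorem to the holomorphic Taylor polynomials of $\chi\Ga(a)$ along $\R$. It yields a symmetric $C^1$ extension $\tilde\Ga$ to $\C$, supported in $[-4,4]\times[-1,1]$, with $|\bar\p\tilde\Ga|\lesssim|\tau|^{N-1}$. Then $M:=Q\tilde\Ga Q^T$ is bounded and symmetric on $\C_+$, and $|\bar\p M|\lesssim\tau^{q'-1}$. Almost everywhere on $\R$ we have $M=\chi\,u\,g\Ga(a)g^{-1}u^T$. Hence $f:=\Im M|_\R$ is supported in $[-3,3]$ and satisfies $|f|\lesssim\rho_\de^{q'}$, and $M$ has characteristic polynomial $P$ almost everywhere on $[-5/2,5/2]$.

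(II) \emph{Its regular part.} Put
\[
\Phi(z)=\frac1\pi\iint_{\C_+}\frac{\bar\p M(\zeta)}{z-\zeta}\,dA(\zeta).
\]
The functions $M-\Phi$ and $\overline{\Phi(\bar z)}$ are holomorphic on $\C_+$, bounded, and $O(1/|z|)$. So $M-2\Re\Phi$ is the boundary value of a function in $H^2(\C_+)$, and its imaginary part is $f$. Writing $\cH$ for the Hilbert transform, we obtain $\Re M=2\Re\Phi-\cH f$ on $\R$.

Let $\psi$ be a cutoff function supported in $[-1/2,1/2]$ and equal to $1$ on $[-1/4,1/4]$. Define
\[
h(t)=\frac1\pi\int\Big(1-\psi\Big(\frac{t-y}{\rho_\de(y)}\Big)\Big)\frac{f(y)}{t-y}\,dy,\qquad A_0:=2\Re\Phi-h.
\]
Then $A_0$ is real symmetric. Split the two integrals by smooth dyadic partitions of unity into the parts where $|t-\zeta|\asymp2^{-j}$, respectively $|t-y|\asymp2^{-j}$. In the first we have $\tau\lesssim2^{-j}$. In the second, the kernel vanishes unless $\rho_\de(y)\lesssim2^{-j}$, and then $|f(y)|\lesssim2^{-jq'}$. So the $l$-th derivative of the $j$-th part is $O(2^{-j(q'-l)})$ in both cases, for each fixed $l$. Since $q'\notin\N$, summation gives $\|A_0\|_{q',[-3,3]}\lesssim1$.

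(III) \emph{The error.} We have $M-A_0=if-(\cH f-h)$. Fix $t\in[-2,2]$, put $r=\rho_\de(t)$, and let $J$ be the interval with center $t$ and radius $r^{nq}/100$. For $t'\in J$,
\[
(\cH f-h)(t')=\cH(f1_{2J})(t')+\frac1\pi\int_{\R\setminus2J}\psi\Big(\frac{t'-y}{\rho_\de(y)}\Big)\frac{f(y)}{t'-y}\,dy.
\]
The first term has $L^2$ norm $\lesssim r^{q'}|J|^{1/2}$. In the second, only points with $|y-t|\lesssim r$ contribute, so it is $O(r^{q'}\log(1/r))$. Hence $|M-A_0|\lesssim r^q$ on a subset of $J$ of positive measure. At some $t'\in J$, therefore, the ordered eigenvalues of $A_0(t')$ are within $Cr^q$ of the $\la_j(t')$. Both are $1/n$-H\"older functions and $|t-t'|\le r^{nq}$, so the same holds at $t$.
\qed\end{demo}

\section{Representations of finite differentiability}

\begin{theorem}\label{uniform}
Let $\al\ge1$, and let $P$ be a curve of hyperbolic polynomials of degree $n$ with coefficients in $\La^{n\al}(J)$. Then $P$ has a representation $A$ on $\frac12J$ with
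\[
\|A\|_{\al,\frac12J}\le C(n,\al)\,\<P\>_{n\al,J}.
\]
If $a_1=0$, then moreover $A$ is of class $\La^q$, for some $q>\al$, near every point at which some $a_2^{(k)}$ with $k<2\al$ does not vanish.
\end{theorem}

The proof is by induction on $n$, the case $n=1$ being trivial. \emph{Until it is complete, we assume the theorem for all degrees less than $n$ and all exponents.}

\begin{lemma}\label{correct}
In the setting of \ref{set}, let $J$ be contained in a tame interval of radius $r$. Let $B$ be a curve of real symmetric matrices with $[B]_{q,J}\le K$ whose ordered eigenvalues are within $Kr^q$ of the $\la_j$ on $J$. With constants that may also depend on $K$, we have:
\begin{enumerate}
\item[(1)] $P$ has a representation $A$ on $\frac12J$ with $\|A-B\|_{q,\frac12J}\lesssim r^q$.
\item[(2)] If $B$ represents $P$ on $J\setminus\frac14J$, then $P$ has a representation $A$ on $J$ with $A=B$ outside $\frac12J$ and $\|A-B\|_{q,J}\lesssim r^q$.
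\end{enumerate}
\end{lemma}

\begin{demo}{Proof}
Let $B_0$ be the Taylor polynomial of $B$ of degree $<q$ at the center $t_0$ of $J$. There is a constant $K_1\ge1$ such that $\|B-B_0\|_{q,J}\le K_1r^q$ and the ordered eigenvalues of both $B$ and $B_0$ are within $K_1r^q$ of the $\la_j$. By the pigeonhole principle there is $s$, with $100K_1r^q\le s\lesssim r^q$, such that none of the numbers $d_{ij}=|\la_i(t_0)-\la_j(t_0)|$ lies in $(s/100,100s)$. Then $d_{ij}\le s/100$ is an equivalence relation. By (T2), we have $|\la_i-\la_j|\le s/25$ on $J$ for equivalent indices, and $|\la_i-\la_j|\ge49s$ otherwise.

Fix a class $\nu$ and an index $i\in\nu$. Let $\mu=\mu_\nu$ be the polynomial which approximates $\la_i$ in (T1). Let $\xi_j$ be the $j$-th root of $P$, or the $j$-th eigenvalue of $B$ or of $B_0$. The circle with center $\mu(t)$ and radius $s$ encloses exactly the $\xi_j(t)$ with $j\in\nu$, and
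\begin{equation}\label{circle}
s/2\le|\mu+w-\xi_j|\asymp s+d_{ij}\qquad\text{on $J$, for }|w|=s.
\end{equation}

(I) \emph{Splitting $B$.} Let $|w|=s$ and $R_0=(\mu+w-B_0)^{-1}$. The function $D=\det(\mu+w-B_0)$ is a polynomial in $t$ of bounded degree, and $\sup_J|D|\lesssim\inf_J|D|$ by \eqref{circle}. The matrix $DR_0$ is also a polynomial of bounded degree, and $|R_0|\le2/s$. By \ref{norms}, $\|R_0\|_{q,J}\lesssim1/s$. Since $|(B-B_0)R_0|\le1/2$ and $\|(B-B_0)R_0\|_{q,J}\lesssim1$, the resolvent
\[
R=(\mu+w-B)^{-1}=R_0\,(1-(B-B_0)R_0)^{-1}
\]
satisfies $\|R\|_{q,J}\lesssim1/s$ as well. Integrate $R$ and $wR$ over $|w|=s$. This shows that the spectral projection $\Pi_\nu$ of $B$ has norm $\lesssim1$ and that $(B-\mu)\Pi_\nu$ has norm $\lesssim s$. By \ref{frames},
\[
B=U\Big(\bigoplus_\nu(\mu_\nu+B_\nu)\Big)U^T,\qquad\|U\|_{q,J}\lesssim1,\quad\|B_\nu\|_{q,J}\lesssim s.
\]

(II) \emph{Splitting $P$.} Put $f(t)=P(t)(\mu(t)+w)$ and $\kappa=\inf_J|f|$. By \eqref{circle}, we have $|f|\asymp\kappa$ and $|\p_wf|\lesssim\kappa/s$ on $J$. By (T3) and \eqref{eta},
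\[
\kappa\gtrsim s^{n-1}r^\be\gtrsim r^N.
\]
Expand the $a_j$ by Taylor's formula and note that $\|\mu\|_{N,J}\lesssim1$. We see that $f$ and $\p_wf$ are polynomials in $t$ of bounded degree, up to errors whose norm $\|\cdot\|_{N,J}$ is $O(r^N)$. Therefore $\|f\|_{N,J}\lesssim\kappa$ and $\|\p_wf\|_{N,J}\lesssim\kappa/s$, whence $\|\p_wf/f\|_{N,J}\lesssim1/s$. So the power sums
\[
\sum_{j\in\nu}(\la_j-\mu)^l=\frac1{2\pi i}\oint_{|w|=s}w^l\,\frac{\p_wf}f\,dw
\]
have norm $\lesssim s^l$. By Newton's identities, $P_\nu:=\prod_{j\in\nu}(x-\la_j+\mu)$ satisfies $\<P_\nu\>_{N,J}\lesssim s$.

(III) \emph{Replacing the blocks.} Each $P_\nu$ has a representation $A_\nu$ on $\frac12J$ with $\|A_\nu\|_{q,\frac12J}\lesssim s$. If $\deg P_\nu<n$, this is the induction hypothesis, because $(n-1)q\le N$. If $\deg P_\nu=n$, then $r^\be\le\si\le s\lesssim r^q$, so $r\asymp s\asymp\si\asymp1$. In that case $P_\nu$ splits, on each of boundedly many overlapping subintervals, into factors of lower degree with bounded norms. We apply the induction hypothesis to the factors and use lemma \ref{glue}.

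Now $A=U(\bigoplus(\mu_\nu+A_\nu))U^T$ proves (1). In case (2), $B_\nu$ represents $P_\nu$ outside $\frac14J$. We glue it to $A_\nu$ on the two components of $\frac12J\setminus\frac14J$ and use the same formula.
\qed\end{demo}

\begin{demo}{Proof of theorem \ref{uniform}}
(I) \emph{Under assumption \eqref{nondeg}, there is a representation with $\|A\|_{q,[-1,1]}\lesssim1$.}

Take $\rho$ from lemma \ref{rho}, $A_0$ from proposition \ref{approx}, and those intervals $J_i$ of a chain for $\rho$ which meet $[-1,1]$. By \ref{rho}(1), we can arrange that $2J_i$ lies in a tame interval of radius $\asymp|J_i|$. Lemma \ref{correct}(1), applied to $B=A_0$ on $2J_i$, gives representations $A^i$ on $J_i$ with $\|A^i-A_0\|_{q,J_i}\lesssim|J_i|^q$.

On an overlap $J'=J_i\cap J_{i+1}$, apply \ref{correct}(2) to $B=A^i+\psi(A^{i+1}-A^i)$, where $\psi$ is a smooth step from $0$ to $1$ within $\frac14J'$. This joins the $A^i$ to a representation $A$ on $\{\rho>0\}$, still with $\|A-A_0\|_{q,J_i}\lesssim|J_i|^q$. On $\{\rho=0\}$ the matrix $A_0$ represents $P$, and there we put $A=A_0$. The assertion follows from \ref{chains}, applied to $A-A_0$.

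(II) \emph{The general case.} We may assume that $J=[-2,2]$, $a_1=0$ and $\<P\>_{N,J}\le1$. Put
\[
\varrho(t)=\max_{0\le k\le2\be}|a_2^{(k)}(t)|^{1/(2\al-k)}\lesssim1.
\]
Since $\|a_2\|_{2\al,J}\lesssim1$, Taylor's formula gives, for $|t'-t|\le c\varrho(t)$, $c\le1$ and $k\le2\be$,
\[
|a_2^{(k)}(t')-a_2^{(k)}(t)|\le Cc^{2\al-2\be}\varrho(t)^{2\al-k}.
\]
Fix $c$ small. Then $\varrho$ is slowly varying, and $|a_2^{(k)}(t')|\ge\frac12\varrho(t)^{2\al-k}$ for an index $k$ at which the maximum $\varrho(t)$ is attained.

Let $J_i$ run through the intervals of a sufficiently fine chain for $\varrho$ which meet $[-1,1]$. By \eqref{dom},
\[
\|a_j\|_{N,4J_i}\lesssim|J_i|^{j\al}+|J_i|^{n\al}\lesssim|J_i|^{j\al}.
\]
Rescale $4J_i$ to $[-4,4]$ and divide the roots by $|J_i|^\al$. The resulting curve satisfies \eqref{nondeg} with $K_0=K_0(n,\al)$. By (I), $P$ has a representation on $J_i$ whose norm $\|\cdot\|_{q,J_i}$ is $O(|J_i|^\al)$. Glue these by lemma \ref{glue}, and put $A=0$ on $\{\varrho=0\}$, where all roots vanish. By \ref{chains}, $A$ has the asserted properties.
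\qed\end{demo}

\begin{theorem}\label{finite}
Let $P(t)$, $t\in I$, be a curve of hyperbolic polynomials whose roots have multiplicity at most $m$. Let $\al\ge1$ and $p\in\N_{>0}$.
\begin{enumerate}
\item[(1)] If the $a_j$ are locally $\La^{m\al}$, then $P$ has a locally $\La^\al$ representation on $I$.
\item[(2)] If the $a_j$ are $C^{mp}$, then $P$ has a $C^p$ representation on $I$.
\end{enumerate}
\end{theorem}

\begin{demo}{Proof}
By lemma \ref{glue} we may work locally, and by the splitting lemma we may assume $m=n\ge2$. Then (1) follows from theorem \ref{uniform}.

For (2), let $a_1=0$. Let $F$ be the set where $a_2^{(k)}=0$ for all $k<2p$, and let $F_0\subseteq F$ be the closed subset where also $a_2^{(2p)}=0$. The points of $F\setminus F_0$ are isolated in $F$. If $t_0\in F$, then by \eqref{dom} the Taylor polynomial of $a_j$ of degree $jp$ at $t_0$ is $c_j(t-t_0)^{jp}$, with $|c_j|\lesssim|c_2|^{j/2}$. By Taylor's formula,
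\begin{equation}\label{littleo}
\|a_j-c_j(t-t_0)^{jp}\|_{np,J}=o(|J|^{jp})\qquad\text{if }\on{dist}(t_0,J)\asymp|J|\to0,
\end{equation}
locally uniformly in $t_0\in F$.

(I) Let $t_0\in F\setminus F_0$, say $t_0=0$. The polynomial with coefficients $t^{-jp}a_j(t)$ tends to $P_c$ as $t\to0$. Since $c_2\ne0$, $P_c$ has at least two distinct roots $y_\nu$. Split accordingly, and shift the roots of the $\nu$-th factor by $-y_\nu$. We get curves $P_\nu$ of degree less than $n$, and \eqref{littleo} shows that $\<P_\nu\>_{np,2J_i}\to0$ along a chain for $|t|$.

Apply theorem \ref{uniform} with the exponent $np/(n-1)>p$, and glue. This gives $C^p$ representations $B_\nu$ of $P_\nu$ on a punctured neighborhood of $0$, with $t^kB_\nu^{(k)}\to0$ for $0\le k\le p$. Thus $A^\sharp=t^p\bigoplus(y_\nu+B_\nu)$ is a $C^p$ representation of $P$ near $0$, and $|(A^\sharp)^{(k)}|\lesssim|c_2|^{1/2}|t|^{p-k}$ there.

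(II) Suppose that $4J$ misses $F_0$, and put $K=\<P\>_{np,4J}|J|^{-p}$. Theorem \ref{uniform} gives a representation $A$ on $2J$ with $[A]_{p,2J}\lesssim K$, which is $C^p$ off the finite set $F\cap2J$. Let $t_0\in F\cap J$. Then $|c_2|^{1/2}\lesssim K$. For small $r$, both $A$ and $A^\sharp$ have norm $\lesssim Kr^p$ on the two intervals $r\le|t-t_0|\le2r$. We glue them there and use $A^\sharp$ in between. The result is a $C^p$ representation on $J$ of norm $\lesssim\<P\>_{np,4J}$.

(III) On a compact subinterval of $I$, take a chain for $\min(\ep,\on{dist}(\cdot,F_0))$, with $\ep$ small. All $c_j$ vanish at points of $F_0$. So \eqref{littleo} gives $\<P\>_{np,4J_i}=o(|J_i|^p)$ as $|J_i|\to0$. Glue the representations from (II) and put $A=0$ on $F_0$. By \ref{chains}, $A$ is $C^p$.
\qed\end{demo}

\begin{examples}\label{sharp}
Theorem \ref{finite} is sharp for all $n=m\ge2$. Below, $\ep>0$ is small enough to make the polynomials hyperbolic.

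(1) The curve
\[
P(t)(x)=\prod_{j=1}^n(x-jt^p)+\ep\,t^{np-1}|t|
\]
is semialgebraic and $C^{np-1,1}$. If $A$ were a $C^p$ representation, then $A=O(|t|^p)$, so $t^{-p}A(t)$ would have a limit at $0$. Its characteristic polynomial would equal $\prod(x-j)\pm\ep$ for both signs. So there is no $C^p$ representation, and in particular there are no $C^p$ roots.

(2) Let $h(t)=e^{-1/t^2}$, let $\phi'=1/h$ for $t\ne0$, and consider
\[
P(t)(x)=\prod_{j=1}^n(x-jh^\al)+\ep\,h^{n\al}\sin\phi.
\]
The $k$-th derivative of the last term is $O(h^{n\al-k})$, so $P$ is $\La^{n\al}$ near $0$, by \ref{chains}. At the zeros of $\sin\phi$, which accumulate at $0$, we have $|\la_j'|\asymp h^{\al-1}$. Suppose that $A$ is a $\La^\ga$ representation with $\ga>\al$. On an interval $J\ni t$ of length $h(t)^{\al/\ga}$ we have $\|A\|_{\ga,J}\lesssim h(t)^\al$. Thus $|\la_j'|\le|A'|\lesssim h^{\al-\al/\ga}$, a contradiction.
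\end{examples}

\section{Smooth representations}

The representation in theorem \ref{finite} depends on $p$. A single smooth one is obtained from the uniform bound together with an approximation property. The classes $\cE_j$ in the proof are a variant of those in \cite[Section 3]{R14}.

\begin{theorem}\label{smooth}
Every curve of hyperbolic polynomials with coefficients in $C^\infty(I)$ has a $C^\infty$ representation on $I$.
\end{theorem}

\begin{demo}{Proof}
We prove the theorem by induction on $n$, together with the following statement.
\begin{enumerate}
\item[(D)] If $P$ is $C^\infty$ and $p\in\N_{>0}$, then every $C^p$ representation $A$ is \emph{approximable}: on each compact subinterval it is a $C^p$-limit of $C^\infty$ representations.
\end{enumerate}
Both are trivial for $n=1$. Let $n\ge2$ and $a_1=0$. Let $F$ be the closed set on which $a_2$ is infinitely flat. By \eqref{dom}, all $a_j$ are infinitely flat on $F$.

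\begin{claim*}[1]
Approximability is a local property, and $A$ is approximable near every $t_0$ with $A(t_0)\ne0$.
\end{claim*}

Let $A_k\to A$ and $B_k\to A$ be approximations on two overlapping intervals. The overlap contains an interval on which the multiplicities of the roots are constant. There the systems $\Pi_k$, $\Pi_k'$ of eigenprojections of $B_k$, $A_k$ are smooth and converge in $C^p$ to that of $A$. So $W_k=W(\Pi_k,\Pi'_k)$ is smooth, tends to $1$ in $C^p$, and $B_k=W_kA_kW_k^T$. Conjugating $A_k$ by $\exp(\psi\log W_k)$, with a fixed smooth step $\psi$, joins the two approximations.

If $A(t_0)\ne0$, then $A(t_0)$ is not scalar. Near $t_0$ we can write
\begin{equation}\label{block}
A=U(A_1\oplus A_2)U^T,\qquad U=U(t_0)\exp Y,
\end{equation}
where $A_1$, $A_2$ and the skew matrix $Y$ are smooth functions of $A$. By the splitting lemma, the $A_i$ have $C^\infty$ characteristic polynomials. Approximate them by induction, and approximate $Y$ by smooth skew matrices.

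\begin{claim*}[2]
Near every $t_0\notin F$ there is a $C^\infty$ representation, and every $C^p$ representation is approximable.
\end{claim*}

Let $t_0=0$, and let $2k$ be the order of $a_2$ at $0$. By \eqref{dom}, the functions $t^{-jk}a_j$ are smooth. The polynomial with these coefficients splits near $0$. Represent its factors by induction and multiply the direct sum by $t^k$. This proves the first assertion.

For $0\le j\le p$, let $\cE_j$ consist of the continuous germs at $0$ of the form $f=\pi+e$, where $\pi$ is a polynomial, $e$ is $C^p$ off $0$, and $e^{(i)}=o(|t|^{j-i})$ for $0\le i\le p$. Thus $\cE_p=C^p$. A \emph{smoothing} of $f\in\cE_j$ is a family $f_r$, for small $r>0$, such that $f_r$ is $C^\infty$ in some neighborhood of $0$, is $C^p$ off $0$, equals $f$ for $|t|\ge r$, and
\[
\sup_{t\ne0}|t|^{i-j}\,|(f_r-f)^{(i)}(t)|\to0\quad\text{as }r\to0,\qquad0\le i\le p.
\]
One obtains a smoothing by cutting off $e$ at scale $r$. Composition with a smooth map $\Psi$ preserves both $\cE_j$ and smoothings. This follows from $\Psi(f)-\Psi(g)=\Psi_1(f,g)(f-g)$, with $\Psi_1$ smooth, and the Leibniz rule.

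We assert that every symmetric $B\in\cE_j$ of size at most $n$ with $C^\infty$ characteristic polynomial has a smoothing by symmetric matrices with the same characteristic polynomial. If the size is $n$, we require that the trace-free part of $B$ is not $O(|t|^l)$ for all $l$. We use induction on the size and then on $j$, and we may assume that $B$ has trace $0$.
\begin{itemize}
\item If $B(0)\ne0$, use \eqref{block}. Smooth the blocks by induction and $Y$ by a cutoff.
\item If $B(0)=0$ and $j\ge1$, then $B/t\in\cE_{j-1}$ has a $C^\infty$ characteristic polynomial, by \eqref{dom}. Multiply a smoothing of $B/t$ by $t$.
\item If $B(0)=0$ and $j=0$, let $\tilde B$ be a local $C^\infty$ representation of the same polynomial. It exists by the first assertion or by induction on $n$. On the two intervals $r/2\le|t|\le r$, the norms $\|\cdot\|_p$ of both $B$ and $\tilde B$ tend to $0$ with $r$. Glue them there by lemma \ref{glue}, and use $\tilde B$ for $|t|\le r/2$.
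\end{itemize}

Taking $j=p$, we get representations $A_r\to A$ in $C^p$, each smooth near $0$. On a fixed punctured neighborhood of $0$ we have $a_2\ne0$. So every $A_r$ is approximable on a fixed neighborhood of $0$, by claim (1). Hence so is $A$.

\begin{claim*}[3]
$P$ has a $C^\infty$ representation.
\end{claim*}

By lemma \ref{glue}, we may work on a compact subinterval. Take a chain for $\min(\ep,\on{dist}(\cdot,F))$, with $\ep$ small. By flatness, $\<P\>_{n(p+1),4J_i}=O(|J_i|^{p+1})$ for each fixed $p$. Theorem \ref{uniform}, with $\al=p+1$, gives a $C^p$ representation on $2J_i$ of norm $O(|J_i|^{p+1})$. It is approximable by claims (1) and (2), because $2J_i$ misses $F$. So there is $\ep_p>0$ such that, whenever $|J_i|\le\ep_p$, there is a $C^\infty$ representation on $J_i$ whose norm $\|\cdot\|_{p,J_i}$ is at most $|J_i|^p$. We may let $\ep_p$ decrease as fast as we wish.

Let $p_i$ be the largest $p$ with $|J_i|\le\ep_p$, and use on $J_i$ the representation belonging to $p_i$. On the finitely many $J_i$ with $|J_i|>\ep_1$ use any smooth representation, and put $p_i=1$. We can arrange that $|p_i-p_{i+1}|\le1$. Glue on $J_i\cap J_{i+1}$ with the exponent $\min(p_i,p_{i+1})$. The result $A$ is $C^\infty$ off $F$, and for all but finitely many $i$,
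\[
|A^{(k)}|\le C(n,p_i)\,|J_i|^{p_i-1-k}\le|J_i|^{p_i-2-k}\quad\text{on }J_i,\qquad k<p_i,
\]
provided that $C(n,p)\ep_p\le1$. Since $p_i\to\infty$ as $|J_i|\to0$, every derivative of $A$ decays faster than any power of $\on{dist}(\cdot,F)$. Extended by $0$ on $F$, the curve $A$ is $C^\infty$.

\begin{claim*}[4]
Statement {\rm(D)} holds.
\end{claim*}

Let $A$ be a $C^p$ representation and $\tilde A$ a $C^\infty$ representation. By \eqref{dom}, the $p$-jets of both vanish on $F$. Replace $A$ by $\tilde A$ where $\on{dist}(t,F)\le r$, and on all components of $I\setminus F$ of length at most $4r$. In the other components, glue the two on the intervals $r\le\on{dist}(t,F)\le2r$. There both have norm $o(r^p)$, locally uniformly. The resulting representations tend to $A$ in $C^p$ on compact sets as $r\to0$. They are smooth near $F$, hence approximable by claims (1) and (2). So $A$ is approximable.
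\qed\end{demo}

\begin{remark}\label{squares}
For $P=x^2-f$, theorem \ref{smooth} says that every non-negative $C^\infty$ function on an open interval is a sum of two squares of $C^\infty$ functions. Unpublished counterexamples to this, attributed to P.~Cohen and to D.~Epstein, have been alluded to in the literature (cf.\ \cite{BBCP}). We know of no written account of them, and the theorem excludes such an example in one variable. In this case the proof uses from sections 3--5 only theorem \ref{uniform} for $n=2$, which is Bony's theorem with a uniform bound.
\end{remark}

\section{Smooth roots}

We return to diagonal representations. \emph{Definable} refers to a fixed o-minimal structure on $(\R,+,\cdot)$. We say that a function $\mu$ has \emph{expansions of order $p$} if, at every point $t$,
\[
\mu(t+h)=\sum_{k=0}^p\mu_{(k)}(t)h^k+o(|h|^p)\qquad(h\to0).
\]
For $p=\infty$ this is required for every finite order.

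\begin{theorem}\label{roots}
Let $p\in\N_{>0}\cup\{\infty\}$. Let $P(t)$, $t\in I$, be a $C^{mp}$ curve of hyperbolic polynomials whose roots have multiplicity at most $m$. Then:
\begin{enumerate}
\item[(1)] The roots admit a parameterization $\mu_1,\dots,\mu_n$ with expansions of order $p$. The unordered tuples $\Theta_k(t)=[\mu_{1,(k)}(t),\dots,\mu_{n,(k)}(t)]$ depend only on $P$.
\item[(2)] The roots admit a $C^p$ parameterization if and only if $\Theta_p$ is continuous (for $p=\infty$: all $\Theta_k$ are continuous).
\item[(3)] If the coefficients are definable, the $\mu_j$ are definable and $C^p$.
\end{enumerate}
\end{theorem}

\begin{demo}{Proof}
(1) By theorems \ref{finite} and \ref{smooth}, it suffices to treat the eigenvalues of a $C^p$ curve $A$ of real symmetric matrices. We use induction on $n$ and assume that $\on{tr}A=0$. The problem is local, because two continuous parameterizations differ by a constant permutation on any interval where the multiplicities are constant, and every overlap contains such an interval.

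Let $F$ be the set where the $p$-jet of $A$ vanishes. Near a point with $A(t_0)\ne0$, use \eqref{block} and induction. A zero $t_0\notin F$ of $A$ is isolated, so we have parameterizations on both sides of $t_0$. Let $k\le p$ be finite. By Rellich's theorem \cite{Rellich}, the Taylor polynomial of $A$ of degree $k$ at $t_0$ has real analytic eigenvalues. They match the eigenvalues of $A$ up to $o(|t-t_0|^k)$. Any two of them either have the same $k$-jet at $t_0$ or differ by at least $c|t-t_0|^k$. Hence, on each side, every continuous root follows a single one of these $k$-jets, and each jet occurs with its multiplicity. A permutation on one side therefore produces expansions of order $k$ at $t_0$. If $p=\infty$, one permutation serves for infinitely many $k$, hence for all.

This gives a parameterization on $I\setminus F$. Extend it by $0$ on $F$, where $|\mu_j|\le|A|$ provides the expansions. Any two parameterizations agree up to a fixed permutation along some sequence tending to $t$. So the $\Theta_k(t)$ do not depend on the choice.

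(2) Necessity is clear. For sufficiency we may assume that $p$ is finite. By Oliver's theorem \cite{Oliver}, a function with expansions of order $p$ and locally bounded coefficient $\mu_{(p)}$ is $p$ times differentiable, and $\mu^{(p)}=p!\,\mu_{(p)}$. So $\mu_{j,(p)}$ has the intermediate value property. It takes its values in the continuously varying finite set $\Theta_p$, and is therefore continuous.

(3) Every continuous parameterization is definable \cite[4.4]{R11}. A definable function of the form $(t-t_0)^kg(t)$, with $g$ continuous, is $C^k$ near $t_0$ \cite[2.5(1)]{R11}. Apply this to the remainder of the expansion of $\mu_j$ of order $k$, for each finite $k\le p$.
\qed\end{demo}

\begin{remark}
For $p=\infty$, part (3) is \cite[4.12(1)]{R11}, and for $p=1$ it is \cite[6.1]{R11}. For finite $p$ it is sharp, by \ref{sharp}(1). The hypotheses of \cite[4.12(2) and 5.2]{R11} and \cite{R14} grow with the orders of contact of the roots, whereas $C^{mp}$ does not involve them. When these orders are small, those results may require fewer derivatives.
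\end{remark}

\begin{corollary}\label{second}
\begin{enumerate}
\item[(1)] A $C^{2m-1,1}$ curve of hyperbolic polynomials whose roots have multiplicity at most $m$ admits a parameterization of its roots in $C^1\cap W^{2,1}_{\rm loc}$.
\item[(2)] Let $P$ be a family of hyperbolic polynomials of degree $n$ with $C^{2n-1,1}$ coefficients on an open set in $\R^d$. Then each sum $\la_k+\dots+\la_n$ is locally semiconvex. In particular, each $\la_k$ is locally a difference of convex functions, and its gradient has locally bounded variation.
\end{enumerate}
\end{corollary}

\begin{demo}{Proof}
(1) By theorem \ref{finite} there is a $C^{1,1}$ representation. The eigenvalues of a $C^{1,1}$ curve of Hermitian matrices admit a parameterization in $C^1\cap W^{2,1}_{\rm loc}$, by \cite{R22}.

(2) Apply theorem \ref{uniform}, with $\al=2$, on all segments of a fixed small length centered at points $t$ of a compact set. We obtain representations $A$ along these segments with $|A(h)+A(-h)-2A(0)|\le Ch^2$, uniformly. The sum of a given number of largest eigenvalues is a convex Lipschitz function of a symmetric matrix. Hence the continuous function $\Sigma=\la_k+\dots+\la_n$ satisfies $\Sigma(t+v)+\Sigma(t-v)-2\Sigma(t)\ge-C|v|^2$ for small $v$, which is semiconvexity.
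\qed\end{demo}

In (1), $W^{2,1}$ cannot be replaced by $W^{2,r}$ with $r>1$, even for $C^\infty$ coefficients, since that would give $C^{1,\theta}$ roots for some $\theta>0$, contrary to \cite{BBCP}.

\begin{thebibliography}{99}

\bibitem{AKLM} D.~Alekseevsky, A.~Kriegl, M.~Losik, and P.~W. Michor, \emph{Choosing roots of polynomials smoothly}, Israel J. Math. \textbf{105} (1998), 203--233.

\bibitem{Bony} J.-M. Bony, \emph{Sommes de carr\'es de fonctions d\'erivables}, Bull. Soc. Math. France \textbf{133} (2005), 619--639.

\bibitem{BBCP} J.-M. Bony, F.~Broglia, F.~Colombini, and L.~Pernazza, \emph{Nonnegative functions as squares or sums of squares}, J. Funct. Anal. \textbf{232} (2006), 137--147.

\bibitem{BCP} J.-M. Bony, F.~Colombini, and L.~Pernazza, \emph{On square roots of class $C^m$ of nonnegative functions of one variable}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{9} (2010), 635--644.

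\bibitem{Bronshtein} M.~D. Bronshtein, \emph{Smoothness of roots of polynomials depending on parameters}, Sibirsk. Mat. Zh. \textbf{20} (1979), 493--501.

\bibitem{COP} F.~Colombini, N.~Orr\`u, and L.~Pernazza, \emph{On the regularity of the roots of hyperbolic polynomials}, Israel J. Math. \textbf{191} (2012), 923--944.

\bibitem{DS} P.~D'Ancona and S.~Spagnolo, \emph{Quasi-symmetrization of hyperbolic systems and propagation of the analytic regularity}, Boll. Unione Mat. Ital. (8) \textbf{1-B} (1998), 169--185.

\bibitem{Dynkin} E.~M. Dyn'kin, \emph{The pseudoanalytic extension}, J. Anal. Math. \textbf{60} (1993), 45--70.

\bibitem{FP} C.~Fefferman and D.~H. Phong, \emph{On positivity of pseudo-differential operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{75} (1978), 4673--4674.

\bibitem{GKVW} A.~Grinshpan, D.~S. Kaliuzhnyi-Verbovetskyi, V.~Vinnikov, and H.~J. Woerdeman, \emph{Stable and real-zero polynomials in two variables}, Multidimens. Syst. Signal Process. \textbf{27} (2016), 1--26.

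\bibitem{Hanselka} C.~Hanselka, \emph{Characteristic polynomials of symmetric matrices over the univariate polynomial ring}, J. Algebra \textbf{487} (2017), 340--356.

\bibitem{HV} J.~W. Helton and V.~Vinnikov, \emph{Linear matrix inequality representation of sets}, Comm. Pure Appl. Math. \textbf{60} (2007), 654--674.

\bibitem{Oliver} H.~W. Oliver, \emph{The exact Peano derivative}, Trans. Amer. Math. Soc. \textbf{76} (1954), 444--456.

\bibitem{PR15} A.~Parusi\'nski and A.~Rainer, \emph{A new proof of Bronshtein's theorem}, J. Hyperbolic Differ. Equ. \textbf{12} (2015), 671--688.

\bibitem{PRsurvey} A.~Parusi\'nski and A.~Rainer, \emph{Perturbation theory of polynomials and linear operators}, arXiv:2308.01299.

\bibitem{R11} A.~Rainer, \emph{Smooth roots of hyperbolic polynomials with definable coefficients}, Israel J. Math. \textbf{184} (2011), 157--182; arXiv:0904.4164.

\bibitem{R14} A.~Rainer, \emph{Differentiable roots, eigenvalues, and eigenvectors}, Israel J. Math. \textbf{201} (2014), 99--122; arXiv:1211.4124.

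\bibitem{R22} A.~Rainer, \emph{Roots of G\aa rding hyperbolic polynomials}, Proc. Amer. Math. Soc. \textbf{150} (2022), 2433--2446; arXiv:2012.01077.

\bibitem{Rellich} F.~Rellich, \emph{St\"orungstheorie der Spektralzerlegung}, Math. Ann. \textbf{113} (1937), 600--619.

\bibitem{WM} N.~Wiener and P.~Masani, \emph{The prediction theory of multivariate stochastic processes. I}, Acta Math. \textbf{98} (1957), 111--150.

\end{thebibliography}

\end{document}
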